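# Unknotting immersed surfaces with cyclic knot group, and hermitian forms over ℤ[t,t⁻¹]

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed simply connected 4-manifold, we determine the genera and numbers of double points for which every immersed oriented surface with knot group ℤ is topologically standard. Smoothly immersed surfaces with knot group ℤ are always topologically standard. The algebraic core is that a unimodular integral lattice has a unique nonsingular hermitian lift to ℤ[t,t⁻¹] if it is indefinite or has rank at most one, and infinitely many otherwise. The indefinite case is the Hambleton–Teichner conjecture.

## 1. Introduction

Let $X$ be a closed, oriented, simply connected topological 4-manifold with intersection form $Q$. A *ℤ-surface of type* $(g,c_+,c_-)$ in $X$ is a closed, connected, oriented, locally flat immersed surface of genus $g$ whose complement has fundamental group $\mathbb Z$. Its only singularities are $c_+$ positive and $c_-$ negative transverse double points. It is *standard* if it is topologically ambiently isotopic to an unknotted surface in a 4-ball with local double points added. Put
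$$C=\langle1\rangle^{c_+}\oplus\langle-1\rangle^{c_-},\qquad c=c_++c_-.$$

**Theorem A.**
1. If $g\ge1$, or $Q\oplus C$ is indefinite, or $Q\oplus C$ has rank at most one, then every ℤ-surface of type $(g,c_+,c_-)$ in $X$ is standard.
2. In all other cases there are infinitely many such surfaces, up to homeomorphism of $X$.
3. If $X$ is smooth, every smoothly immersed ℤ-surface in $X$, of any type, is standard.

For example, $S^4$ contains infinitely many ℤ-spheres with exactly two double points, both positive. Only the standard one is isotopic to a smooth immersion.

Let $\Lambda=\mathbb Z[t^{\pm1}]$, with $\bar t=t^{-1}$. A *form* is a finitely generated free module $M$ with a hermitian pairing $h$. Setting $t=1$ gives an integral lattice $M(1)$. The form is *extended* if $M\cong L_\Lambda:=L\otimes\Lambda$ for a lattice $L$, which must then be $M(1)$.

**Theorem B.** Let $L$ be a nonsingular integral lattice.
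1. If $L$ is indefinite or has rank at most one, every nonsingular form $M$ with $M(1)\cong L$ is extended.
2. Otherwise there are infinitely many isometry classes of nonsingular forms $M$ with $M(1)\cong L$.

**Corollary C.** Let $Y$ be a closed oriented 4-manifold with $\pi_1Y=\mathbb Z$. If $Y$ is indefinite or smooth, it is homeomorphic to the connected sum of $S^1\times S^3$ and a simply connected manifold. For every $b_2\ge2$ there are infinitely many definite topological $Y$ that do not split in this way.

### Previous results

For embedded ℤ-surfaces in $S^4$, unknotting is due to Freedman–Quinn [FQ] for $g=0$ and Conway–Powell [CP] for $g\ge3$. The cases $g=1,2$ are in a 2026 preprint of Conway, which I know through its statement in [Jab, §1.2]. An earlier argument of Hillman–Kawauchi relied on a splitting claim that turned out to be false; see [CP, §1.1]. Sunukjian [Sun] treated embedded surfaces when $b_2(X)-|\sigma(X)|\ge6$.

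For immersed surfaces, Conway–Miller [CM] proved that the equivariant intersection form of the exterior detects the standard surface. They raised the question whether this form is always standard in $S^4$. They proved that it is for spheres with one double point.

Hambleton–Teichner [HT] proved Theorem B(1) when $\operatorname{rank}-|\text{signature}|\ge6$, conjectured it for all indefinite forms, and found a non-extended definite form of rank four. Friedl–Hambleton–Melvin–Teichner [FHMT] found infinitely many of rank four and conjectured the smooth case of Corollary C. Kawauchi [K3] recorded the existence of non-split manifolds with $b_2=2$ or $3$ as unknown.

Kawauchi [K1, K2] has published geometric arguments for the two splitting assertions of Corollary C, and hence for Theorem B(1) and for unknotting smooth embedded ℤ-spheres. The later literature has not treated these as settled. Conway–Powell report that an independent account is considered desirable [CP, §1.1], and the smooth assertion is still called a conjecture in [Tor].

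### What is new

Theorem A answers the Conway–Miller question completely, in every $X$. Theorem B(2) answers the question in [K3] and covers every definite lattice. To my knowledge, these go beyond all earlier results and claims. The proof of Theorem B(1) is purely algebraic and uses neither Kawauchi's arguments nor any stable cancellation theorem.

### Method

The starting point is Lightfoot's computation [Lig, Lemmas 6 and 9]. Surgering a torus along a curve dual to a meridian multiplies equivariant intersection numbers by $1-t$. For the linking torus of a double point, two successive surgeries give $(1-t)^2$.

We run this backwards. In §7 we divide these factors out of the form of a surface exterior, keeping track of them through its boundary linking form. The result is a nonsingular form, to which Theorem B applies.

To prove Theorem B(1), we combine Kneser's neighbouring lattices [Kn] with Seshadri's strategy [Ses] of lifting automorphisms from characteristic $p$.

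## 2. Preliminaries

In §§2–5, $\Lambda$ denotes $O[t^{\pm1}]$, where $O$ is $\mathbb Z$, $\mathbb Z_{(2)}$ or $\mathbb Q$ as indicated. Pairings are linear in the first variable. Lattice pairings are written $(\ ,\ )$. The hyperbolic plane $H$ has isotropic basis $e,f$ with $(e,f)=1$. A vector is *unimodular* if its coordinates generate the unit ideal.

The self-conjugate elements of $\Lambda$ form the ring $O[x]$, where $x=t+t^{-1}$. Each such element $r$ can be written $r=r|_{t=1}+a+\bar a$. The self-conjugate units are constants, so nonsingular forms of rank one are extended.

We use three classical facts.

* **(F1)** Finitely generated projective modules over $O[x]$ and $O[t^{\pm1}]$ are free [Ses, Sw]. These rings have global dimension at most two. Hence kernels of maps between finitely generated free modules are free, and so are finitely generated reflexive modules.
* **(F2)** (Birkhoff factorisation [HM].) Every matrix in $GL_n(\mathbb Q[t^{\pm1}])$ equals $A_-\operatorname{diag}(t^{k_i})A_+$, with $A_+\in GL_n(\mathbb Q[t])$ and $A_-\in GL_n(\mathbb Q[t^{-1}])$.
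* **(F3)** An indefinite nonsingular $\mathbb Z$-lattice of rank at least three has an orthogonal summand $H$ [MH, Ch. II].

**Lemma 1.** In a nonsingular form, a unimodular isotropic vector $v$ lies in an extended orthogonal summand of rank two.

*Proof.* Choose $w$ with $h(v,w)=1$, and write $h(w,w)=r+a+\bar a$ with $r=h(w,w)|_{t=1}$. Then $v,\,w-av$ have Gram matrix $\begin{pmatrix}0&1\\1&r\end{pmatrix}$. ∎

The next lemma adapts the standard proof of Harder's theorem on forms over polynomial rings.

**Lemma 2.** Every nonsingular form over $\mathbb Q[t^{\pm1}]$ is extended.

*Proof.* Write $h(v,w)=\bar w^TAv$ and factor $A$ by (F2). Since $\det A$ is constant, some $k_i\le0$. Let $v$ be the $i$th column of $A_+^{-1}$. It is unimodular, and both $\bar v$ and $Av$ have entries in $\mathbb Q[t^{-1}]$. So the self-conjugate element $h(v,v)$ is constant. If it is nonzero, split off $v$. Otherwise use Lemma 1. Now induct on the rank. ∎

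## 3. Rank two

**Proposition 3.** Let $O=\mathbb Z$ or $\mathbb Z_{(2)}$. A nonsingular form $M$ of rank two is extended if $M(1)\otimes\mathbb Q$ is isotropic.

*Proof.* Write $h(v,w)=v^TG\bar w$. The constant $-\det G$ is the square of a unit of $O$, so we may assume $\det G=-1$. Put
$$\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \omega(v,w)=v^T\Omega w,\qquad Jw=\Omega^{-1}G\bar w.$$
Then $h(v,w)=\omega(v,Jw)$. The map $J$ is antilinear, and
$$J^2=\Omega^{-1}G\Omega^{-1}G^T=(\det G)\Omega^{-2}=1.$$
At $t=\pm1$ it induces an involution of $O^2$ of determinant $-1$. The map $-t^{-1}J$ is also an antilinear involution with this property. A vector fixed by either map is isotropic. By Lemma 1, it suffices to find a unimodular one.

*Step 1: the fixed module.* By (F1), $F=\ker(J-1)$ is free over $O[x]$. It has rank two by Galois descent for $\mathbb Q(t)/\mathbb Q(x)$. The identity
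$$(t-t^{-1})y=(ty+J(ty))-t^{-1}(y+Jy)$$
shows that $(t^2-1)M\subset\Lambda F$.

Let $e_\pm\in O^2$ generate the fixed module of $J$ at $t=\pm1$. These vectors are unimodular. Evaluation at $t=\pm1$ maps $F$ into $Oe_\pm$. The image contains $2e_\pm$, the value of $e_\pm+Je_\pm$. Since $v(1)\equiv v(-1)\pmod2$ for all $v$, the two images are $\kappa Oe_\pm$ for the same $\kappa\in\{1,2\}$. Write
$$v(\pm1)=\kappa\,\phi_\pm(v)\,e_\pm\qquad(v\in F).$$
The maps $\phi_\pm:F\to O$ are onto and factor through $F/(x\mp2)F$.

For every basis $u,w$ of $F$ we have
$$\omega(u,w)=\text{unit}\cdot(t-1)(t+1).\tag{1}$$
Indeed, the cokernel of the matrix $(u\ w)$ is killed by $t^2-1$, so its determinant divides $(t^2-1)^2$. Over the discrete valuation ring $\Lambda_{(t\mp1)}$, the matrix has rank one modulo the uniformiser, and its cokernel is killed by the uniformiser. So its determinant has valuation one.

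*Step 2: we may assume $\kappa=1$.* Suppose $\kappa=2$. Choose a basis with $\phi_+(u)=0$ and $\phi_+(w)=1$. Then $u'=u/(t-1)$ lies in $M$. Dividing (1) by $t-1$ and setting $t=1$ shows that $\omega(u'(1),e_+)$ is a unit, so $u'(1)$ is unimodular. Also $Ju'=-tu'$. Thus $-t^{-1}J$ fixes $u'$ and has $\kappa=1$. Replace $J$ by it.

*Step 3: some basis of $F$ has a first vector $v$ with both $\phi_\pm(v)$ units.* Choose a basis with $\phi_+(u)=1$ and $\phi_+(w)=0$. Then $a=\phi_-(u)$ is odd, and it is coprime to $b=\phi_-(w)$. If $O=\mathbb Z_{(2)}$, take $v=u$.

Suppose $O=\mathbb Z$. Since $\gcd(a,4b)=1$, there are $\alpha\equiv1$ and $\beta\equiv0\pmod4$ with $a\alpha+b\beta=\pm1$. Then $(\alpha,\beta)^T$ is the first column of a matrix $\gamma$ in the principal congruence subgroup $\Gamma(4)\subset SL_2(\mathbb Z)$.

The group $\Gamma(4)$ is the normal closure of $\begin{pmatrix}1&4\\0&1\end{pmatrix}$. Indeed, the corresponding quotient of $PSL_2(\mathbb Z)$ is the $(2,3,4)$ triangle group, of order 24. So the normal closure has index at most $48=|SL_2(\mathbb Z/4)|$.

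Write $\gamma$ as a product of conjugates of $\begin{pmatrix}1&\pm4\\0&1\end{pmatrix}$, and replace each of these entries $\pm4$ by $\pm(2-x)$. This gives $\gamma(x)\in SL_2(\mathbb Z[x])$ with $\gamma(2)=I$ and $\gamma(-2)=\gamma$. Its first column gives the required $v$.

By (1), a maximal ideal of $\Lambda$ containing the coordinates of $v\in M$ contains $t-1$ or $t+1$. This is impossible, because $v(1)$ and $v(-1)$ are unimodular. So $v$ is unimodular in $M$. ∎

## 4. Shifts and neighbours

Let $V$ be a nonsingular symmetric bilinear space over a field of any characteristic. For a nonsingular subspace $W$, the *shift* $\sigma_W$ is the isometry of $V[t^{\pm1}]$ that multiplies $W$ by $t$ and fixes $W^\perp$. Such factors are familiar from the factorisation of paraunitary matrices.

**Lemma 4.** If $\dim V\ge3$, the group generated by the shifts carries any unimodular isotropic $v\in V[t^{\pm1}]$ into $V$.

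*Proof.* Note that $\sigma_V=t$. Choose $v=v_0+\dots+v_dt^d$ in the orbit, with $v_0,v_d\ne0$ and $d$ minimal. Suppose $d\ge1$. The coefficient of $t^d$ in $h(v,v)=0$ gives $(v_0,v_d)=0$.

*Case 1: $v_0,v_d$ are independent.* There is a nonsingular $W$ that contains $v_0$ and is orthogonal to $v_d$. If $(v_0,v_0)\neq0$, take the line through $v_0$. Otherwise take $W=\langle v_0,y\rangle$, where $(y,v_0)=1$ and $(y,v_d)=0$. All exponents of $\sigma_Wv$ lie in $[1,d]$, contradicting minimality.

*Case 2: $v_0,v_d$ are proportional.* Then $(v_0,v_0)=0$. Since $v$ is unimodular, some $v_j$ is not a multiple of $v_0$. The affine hyperplane $\{y:(y,v_0)=1\}$ spans $V$, so it contains some $y\notin\langle v_0,v_j\rangle$. The plane $W=\langle v_0,y\rangle$ is nonsingular and does not contain $v_j$.

The $W^\perp$-component of $v$ is therefore nonzero, with exponents in $[1,d-1]$. Apply a power of $\sigma_{W^\perp}$ to make its lowest exponent zero. This leaves $v_d$ unchanged and makes $v_0$ independent of it. We are now in Case 1. ∎

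Let $O=\mathbb Z$ or $\mathbb Z_{(2)}$, and let $p$ be a prime that is not invertible in $O$. Let $M,M'$ be nonsingular forms with $M\otimes\mathbb Q=M'\otimes\mathbb Q$. Call $M'$ a *$p$-neighbour of $M$ along $v$* if $v\in M/pM$ is unimodular and isotropic, and
$$M'\supset\{y\in M: h(y,v)=0\text{ in }\Lambda/p\}.$$
Nonsingular submodules split off orthogonally, so we have the following.

> **(∗)** If $M=P\oplus R$ orthogonally and $v\in P/pP$, then $M'=P'\oplus R$, where $P'$ is nonsingular and $P'\otimes\mathbb Q=P\otimes\mathbb Q$.

**Lemma 5.** Let $M,N$ be nonsingular forms with $M\otimes\mathbb Q=N\otimes\mathbb Q$. There is a chain of successive $p$-neighbours $M=M_0,\dots,M_r$ with $M_i[1/p]=M[1/p]$ for all $i$, and $M_r\otimes\mathbb Z_{(p)}=N\otimes\mathbb Z_{(p)}$.

*Proof.* Let $D$ be the discrete valuation ring obtained by localising $\Lambda$ at $p\Lambda$. A free module is the intersection of its localisations at height one primes. So it suffices to achieve $DM_r=DN$. We induct on the length of $DM/(DM\cap DN)$.

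If $DN\subset DM$, the two are equal by duality. Otherwise let $k\ge1$ be least with $p^kDN\subset DM$, and choose $u\in p^kDN\setminus pDM$. Then $h(u,u)\in p^2D$. Put
$$M^-=\{y\in DM:h(y,u)\in pD\},\qquad M^+=M^-+D\,u/p.$$
The pairing is $D$-valued on $M^+$, and $M^-$ has colength one in both $DM$ and $M^+$. So $M^+$ is nonsingular. Moreover $DM\cap DN\subset M^-$ and $u/p\in DN\setminus DM$. Hence $M^+/(M^+\cap DN)$ has smaller length than $DM/(DM\cap DN)$.

Set $M_1=M[1/p]\cap M^+$. It lies between $pM$ and $p^{-1}M$, and satisfies $M_1[1/p]=M[1/p]$ and $DM_1=M^+$. It is the intersection of its height one localisations, so it is reflexive and hence free. It is nonsingular over both $\Lambda[1/p]$ and $D$, and therefore over their intersection $\Lambda$.

Since $\Lambda/p$ is a principal ideal domain, the reduction of $u$ is an $\mathbb F_p(t)$-multiple of a unimodular $v\in M/pM$. Then $M_1$ is a $p$-neighbour of $M$ along $v$. ∎

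## 5. Indefinite forms are extended

**Proposition 6.** Let $O=\mathbb Z$, let $p$ be odd, and let $L=H\oplus N$ be a nonsingular lattice with $N\ne0$. Every $p$-neighbour of $L_\Lambda$ is extended.

*Proof.* Put $A=\mathbb F_p[t^{\pm1}]$. For isotropic $z\in H_A$ and any $u\in N_A$, the Eichler transformation
$$E_{z,u}(y)=y+h(y,z)u-h(y,u)z-\tfrac12h(u,u)h(y,z)z$$
is an isometry of $L_A$. Let $\mathcal E$ be the group these generate.

*Every element of $\mathcal E$ lifts to an isometry of $L_\Lambda$.* We can lift $u$ to $2N_\Lambda$. It then suffices to lift $z=ae+bf$ to an isotropic vector of $H_\Lambda$, which need not be unimodular.

This is clear if $ab=0$. Otherwise, after removing a common factor, assume that $a,b$ are coprime. From $a\bar b+b\bar a=0$ we get $\bar a=\epsilon t^ka$ and $\bar b=-\epsilon t^kb$, for some $k$ and $\epsilon=\pm1$. Given any lifts $a_0,b_0$, the elements
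$$\tfrac{p+1}2(a_0+\epsilon t^{-k}\bar a_0),\qquad \tfrac{p+1}2(b_0-\epsilon t^{-k}\bar b_0)$$
are lifts satisfying the same two equations. They define an isotropic lift of $z$.

*Every constant vector $y=ae+bf+n\in L/pL$ is carried into $H/pH$ by a constant element of $\mathcal E$.* If $b\ne0$, use $E_{e,-n/b}$. The case $a\ne0$ is symmetric. If $a=b=0$ and $n\ne0$, first apply $E_{e,u}$ with $(n,u)\neq0$.

The isometry group $U(H_A)$ normalises $\mathcal E$, because $gE_{z,u}g^{-1}=E_{gz,u}$. So $\mathcal G=U(H_A)\,\mathcal E$ is a group. By the previous paragraph, the shift along any nonsingular line is $\mathcal E$-conjugate into $U(H_A)$. Since $p$ is odd, every shift is a product of shifts along lines. So $\mathcal G$ contains all shifts.

Consider a neighbour along $v$. By Lemma 4 and the statement about constant vectors, some $g_1g_2$ with $g_1\in U(H_A)$ and $g_2\in\mathcal E$ carries $v$ into $H_A$. Then $g_2v\in H_A$. After applying a lift of $g_2$, we may assume $v\in H_A$. Now apply (∗) and Proposition 3. ∎

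**Proposition 7.** Let $O=\mathbb Z_{(2)}$, and let $L=H\oplus N$ be a nonsingular $O$-lattice with $N\ne0$. Every 2-neighbour $M'$ of $L_\Lambda$ is extended.

*Proof.* Every nonsingular subspace of $L/2L$ lifts to an orthogonal summand of $L$, so all shifts lift. By Lemma 4, we may assume that $M'$ is a neighbour along a nonzero isotropic $v\in L/2L$. Call $v$ *characteristic* if $(y,v)\equiv(y,y)\pmod 2$ for all $y\in L$.

*(a) Suppose $v$ is not characteristic.* We find an isotropic $e'\in L$ with $(e',v)$ odd. If $v\notin N/2N$, take $e$ or $f$. Otherwise the functional $(\cdot,v)$ on $N/2N$ is nonzero and differs from the functional $u\mapsto(u,u)$. So some $u\in N$ has $(u,u)$ even and $(u,v)$ odd. Take $e'=e+u-\frac12(u,u)f$.

Now $e'$ and a lift of $v$ span a nonsingular isotropic plane. So $M'$ is extended, by (∗) and Proposition 3.

*(b) Consequence: a nonsingular form $M$ of rank three over $O[t^{\pm1}]$ is extended if $M(1)\otimes\mathbb Q$ is isotropic.*

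Any isotropic nonsingular $O$-lattice of rank three splits off $H$. To see this, take a unimodular isotropic vector and a dual vector. The complement of their span is generated by a vector of odd square. Add it to the dual vector if necessary to make the square even, and then subtract a multiple of the isotropic vector.

In odd rank, characteristic vectors have odd square, so (a) covers every 2-neighbour. By Lemmas 2 and 5, a chain of 2-neighbours joins $M(1)_\Lambda$ to $M$. This proves (b).

*(c) Suppose $v$ is characteristic.* Then $v$ has a lift $z\in N$. If $(z,z)\in8O$, then $z+2e-\frac14(z,z)f$ is an isotropic lift of $v$. With a dual vector it spans a nonsingular isotropic plane, and we finish as in (a).

Assume $(z,z)\notin8O$. Since $(z,z)$ is even, $z$ and a dual vector in $N$ span a nonsingular plane $P$. Write $L=H\oplus P\oplus N'$. By (∗),
$$M'=H_\Lambda\oplus P'\oplus N'_\Lambda .$$

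The nonsingular lattice $P'(1)\subset P\otimes\mathbb Q$ strictly contains $P_0=\{y\in P:(y,z)\in2O\}$. It therefore lies in the dual lattice $P+Oz/2$ of $P_0$. Vectors of $P\setminus P_0$ have odd square. Vectors $z/2+y$ with $y\in P$ have square congruent to $(z,z)/4$ modulo $2O$, so their square is not in $2O$. Hence $P'(1)$ contains a vector whose square is a unit $r$. Lift this vector to $w\in P'$.

As in Lemma 1, the span of $e$ and $f+w$ is isometric to $\begin{pmatrix}0&1\\1&r\end{pmatrix}\cong\langle r\rangle\oplus\langle-r\rangle$. Its orthogonal complement in $H_\Lambda\oplus P'$ is isometric to $e^\perp/\Lambda e\cong P'$. Thus
$$H_\Lambda\oplus P'\cong\langle r\rangle\oplus\big(\langle-r\rangle\oplus P'\big).$$
The bracketed form has rank three and is isotropic at $t=1$. It is extended by (b), and so $M'$ is extended. ∎

**Proof of Theorem B(1).** Ranks at most two are covered by §2 and Proposition 3. Let $L=M(1)$ be indefinite of rank at least three.

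By Lemma 2, identify $M\otimes\mathbb Q$ with $L_\Lambda\otimes\mathbb Q$. Lemma 5, over $\mathbb Z$, gives a chain of 2-neighbours $L_\Lambda=M_0,\dots,M_r$ with $M_r\otimes\mathbb Z_{(2)}=M\otimes\mathbb Z_{(2)}$. Each $M_i(1)$ is rationally isometric to $L$, so it splits off $H$ by (F3). By Proposition 7 and induction, each $M_i\otimes\mathbb Z_{(2)}$ is extended. Hence
$$M\otimes\mathbb Z_{(2)}\cong L_\Lambda\otimes\mathbb Z_{(2)}.$$

Now identify the rational forms by this new isometry. Then $M$ and $L_\Lambda$ agree after tensoring with $\mathbb Z_{(p)}$, except at finitely many odd primes $p$. Apply Lemma 5 at each of these primes in turn. This joins $L_\Lambda$ to $M$ by neighbours at odd primes. By (F3) and Proposition 6, every form in the chain is extended. ∎

## 6. Definite forms

From now on $\Lambda=\mathbb Z[t^{\pm1}]$. By changing sign, it suffices to treat positive definite forms. Write $\|y\|^2$ for the constant coefficient of $h(y,y)$.

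**Proof of Theorem B(2).** Choose nonzero orthogonal vectors $f,u\in L$, with squares $a,b$. Choose an odd prime $p\nmid ab$ for which $-ab$ is a square modulo $p$. By Hensel's lemma, some $e=f+ru$ has $(e,e)\equiv0\pmod{p^2}$. Also $(e,f)=a$ is prime to $p$.

Let $L'=\{y\in L:(y,e)\equiv0\bmod p\}$. Its dual lattice is $L+\mathbb Ze/p$. The quotient of this dual by $L'$ is an $\mathbb F_p$-space with basis $f,e/p$. For $m\ge1$, put
$$\beta=\sum_{j=1}^m\big(t^{5^j}-t^{-5^j}\big),\qquad w=f+\beta e/p,\qquad M_m=L'_\Lambda+\Lambda w.$$
Since $\bar\beta=-\beta$,
$$h(\gamma f+\eta e/p,\;w)\equiv(\eta-\gamma\beta)\,a/p\pmod\Lambda .$$
It follows that $M_m$ equals its own dual. So it is free by (F1), and nonsingular. Evaluation at $t=1$ maps it onto $L'+\mathbb Zf=L$, so $M_m(1)\cong L$.

Let $y\in M_m\setminus L'_\Lambda$. Then $y\equiv\gamma w$ modulo $L'_\Lambda$, where $\gamma\in\mathbb F_p[t^{\pm1}]$ has $k\ge1$ terms. By uniqueness of balanced base 5 expansions, distinct translates of the support of $\beta$ meet in at most two points. So $\gamma\beta$ has at least $2m-2(k-1)$ terms.

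Thus $y$ has at least $\max(k,\,2m-2k+2)\ge2m/3$ nonzero coefficients, each in $p^{-1}L$. This gives
$$\|y\|^2\ge \frac{2m}{3p^2}.$$
Every generating set of $M_m$ contains such a $y$. Any fixed form has a finite generating set, so it is isometric to only finitely many of the $M_m$. ∎

The next lemma is also asserted in [K2]. We give a direct proof.

**Lemma 8.** If $Y$ is a closed, smooth, definite 4-manifold with $\pi_1Y=\mathbb Z$, its equivariant intersection form $K$ is extended.

*Proof.* The intersection lattice of the $n$-fold cyclic cover is $K_n=K/(t^n-1)K$, paired by the coefficient of the identity [FHMT, Lemma 2.2].

Let $G$ be a Gram matrix of $K$, with exponents in $[-d,d]$. It is invertible on the unit circle and positive definite at $1$. So there is $\epsilon>0$ with $G(\zeta)\ge\epsilon I$ whenever $|\zeta|=1$. Hence $\|\cdot\|^2$ and all the $K_n$ are positive definite. By Donaldson's theorem [Don], every $K_n$ has an orthonormal basis.

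Suppose $K\ne0$. Take $n>d/\epsilon$ and a vector $v=\sum_{j\in\mathbb Z/n}v_jt^j$ of square one in $K_n$. Parseval's identity gives $\epsilon\sum|v_j|^2\le1$, so at most $1/\epsilon$ of the integer vectors $v_j$ are nonzero. After multiplying by a power of $t$, we may assume the support lies in $[0,n-d-1]$.

The corresponding lift $\tilde v\in K$ has $\|\tilde v\|^2=1$. For $j\ne0$, the unit vectors $\tilde v$ and $t^j\tilde v$ are not proportional. By Cauchy–Schwarz their integer inner product is zero. So $h(\tilde v,\tilde v)=1$ and $K=\langle1\rangle\oplus K'$.

Each $K'_n$ is an orthogonal summand of $K_n$, so it also has an orthonormal basis. Repeat the argument with $K'$. ∎

**Proof of Corollary C.** Closed oriented 4-manifolds with fundamental group $\mathbb Z$ are classified by their equivariant form and Kirby–Siebenmann invariant, and every nonsingular form occurs ([FQ, Theorem 10.7A], [SW]). If the form is $L_\Lambda$, Freedman's theorem supplies a simply connected manifold with form $L$ and the same Kirby–Siebenmann invariant. Thus $Y$ splits exactly when its form is extended. Apply Theorem B and Lemma 8. ∎

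## 7. Surfaces

Put $s=1-t$, so that $s\bar s=s+\bar s$. For a form $M$ with nonzero determinant, let $M^\#\subset M\otimes_\Lambda\mathbb Q(t)$ be its dual. Let $\partial M=M^\#/M$, with its $\mathbb Q(t)/\Lambda$-valued pairing.

The exterior $E$ of a ℤ-surface carries such a form on $H_2(E;\Lambda)$ [CP, CM]. For the standard surface in $X$ it is
$$M_0=Q_\Lambda\oplus\begin{pmatrix}0&s\\\bar s&0\end{pmatrix}^{\oplus g}\oplus s\bar s\,C_\Lambda .$$
We use two results of Conway–Miller.

* **(CM1)** A form $M$ with nonzero determinant is the form of a ℤ-surface of type $(g,c_+,c_-)$ in $X$ if and only if
$$\partial M\cong\partial M_0\quad\text{and}\quad M(1)\cong Q\oplus\langle0\rangle^{2g+c}.\tag{2}$$
This is [CM, Theorem 1.8]. There the first condition says that $M$ presents the Blanchfield form of a 3-manifold depending only on the type. The form $M_0$ is one such presentation.
* **(CM2)** A ℤ-surface of this type with form isometric to $M_0$ is carried to the standard surface by an orientation-preserving homeomorphism of $X$. This is [CM, Theorem 1.1] together with its extension to general $X$; see [CM, §1.2].

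By the topological disc theorem, an orientation-preserving homeomorphism of $X$ is isotopic to one that is the identity on a given locally flat 4-ball. So the surface in (CM2) is standard.

We now divide out the factors of $s$.

**Lemma 9.** Suppose $M$ satisfies (2). There is a nonsingular form $K$ with $sK\subset M\subset K$ and the following properties.

1. $K(1)=Q\oplus P_1\oplus\dots\oplus P_g\oplus C$, where $P_i$ has a basis $e_i,f_i$ with $(e_i,e_i)=0$ and $(e_i,f_i)=1$. The submodule $M$ is the preimage of $B=Q\oplus\langle e_1,\dots,e_g\rangle$.
2. If $K$ is extended, then $M\cong M_0$.
3. If $g=0$ and $C$ is definite or zero, then $K$ is the only nonsingular form of the same rank that contains $M$.

*Proof.* (1) The form $M_0$ is the submodule of $K_0=(Q\oplus H^g\oplus C)_\Lambda$ spanned by $Q$, the $e_i$, the $sf_i$ and $sC$. The submodule $K_0/M_0\cong(\Lambda/s)^{g+c}$ of $\partial M_0$ is its own annihilator. Transport it to $\partial M$, and let $K\subset M^\#$ be its preimage. Then $K=K^\#$, so $K$ is free and nonsingular. Also $K/M\cong(\Lambda/s)^{g+c}$.

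Thus $B=M/sK$ is a direct summand of $K(1)$ of corank $g+c$. The surjection $M(1)\to B$ preserves pairings. By (2), $B=Q\oplus I$, where the radical $I$ has rank $g$.

Choose a basis $e_i$ of $I$ and dual vectors $f_i\in Q^\perp$. Adding multiples of the $e_j$ makes the $f_i$ mutually orthogonal. Hence
$$K(1)=Q\oplus P_1\oplus\dots\oplus P_g\oplus C',\qquad B^\perp=I\oplus C',$$
for some nonsingular lattice $C'$. Moreover,
$$M^\#=\{y/s: y\in K,\ y(1)\in B^\perp\}.\tag{3}$$
The integer pairing $(s\bar s\,h)|_{t=1}$ on $M^\#$ descends to $\partial M$ and is determined by the linking pairing. By (3), its quotient by the radical is $C'$. The same construction for $M_0$ gives $C$. So $C'\cong C$.

(2) Choose an isometry $K\cong K(1)_\Lambda$ that is the identity at $t=1$. Then $M$ is spanned by $Q$, the $e_i$, the $sf_i$ and $sC$. Put $m_i=(f_i,f_i)$. The vector $sf_i-m_ie_i$ has square $m_i(s\bar s-s-\bar s)=0$, and it pairs with $e_i$ to give $s$. So $M\cong M_0$.

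(3) Any such form $K'$ lies in $M^\#$. Suppose $y/s\in K'$, with $y$ as in (3). Then $h(y,y)\in s\bar s\Lambda$, so $y(1)\in C$ is isotropic. Hence $y(1)=0$ and $y/s\in K$. Thus $K'\subset K$, and equality follows by duality. ∎

**Proof of Theorem A(1).** Apply Lemma 9 to the form $M$ of the surface. Under the hypotheses, $K(1)$ is indefinite or has rank at most one. So $K$ is extended by Theorem B(1), and $M\cong M_0$. Apply (CM2). ∎

**Proof of Theorem A(2).** Here $g=0$, and $L=Q\oplus C$ is definite of rank at least two. Let $K$ be any nonsingular form with $K(1)=L$, and let $M\subset K$ be the preimage of $Q$. We verify (2).

Choose a basis of $K$ lifting bases of $Q$ and $C$. Multiplying the last $c$ vectors by $s$ gives a basis of $M$. So $M(1)\cong Q\oplus\langle0\rangle^c$.

Write the Gram matrix of $K$ as $G\equiv G_0+sG_1\pmod{s^2}$, with $G_0,G_1$ integral. Since $\bar s\equiv-s\pmod{s^2}$, the matrix $G_1$ is skew-symmetric. Write $G_1=U^T-U$ with $U$ integral, and set $T=UG_0^{-1}$. Then
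$$(1+sT)\,G\,(1+\bar sT^T)\equiv G_0\pmod{s^2}.$$
So $K/s^2K\cong L_\Lambda/s^2L_\Lambda$, by an isometry that is the identity at $t=1$.

By (3), multiplication by $s$ identifies $\partial M$ with the subquotient $sM^\#/sM$ of $K/s^2K$, paired by $h/(s\bar s)$. This depends only on the form $K/s^2K$ and the sublattice $Q\subset K(1)$. Hence $\partial M\cong\partial M_0$.

By (CM1), $M$ is the form of a ℤ-surface of the required type. By Lemma 9(3), $M$ determines $K$. Theorem B(2) therefore gives infinitely many non-isometric $M$. A homeomorphism of pairs preserves $M$ up to sign and the substitution $t\mapsto t^{-1}$. So there are infinitely many surfaces up to homeomorphism. ∎

**Proof of Theorem A(3).** By part (1), we may assume that the surface $S$ is a sphere and that $Q\oplus C$ is definite. Since $H_1(X\setminus S)=\mathbb Z$, the sphere is null-homologous.

Blow up each positive double point with $\mathbb{CP}^2$ and each negative one with $\overline{\mathbb{CP}}{}^2$. With these orientations, the two sheets meet the exceptional sphere with opposite signs. The proper transform is therefore a null-homologous smooth embedded sphere $S'$ in the blown-up manifold $X'$.

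Deleting the exceptional spheres from $X'\setminus S'$ gives $X\setminus S$. So $\pi_1(X\setminus S)\to\pi_1(X'\setminus S')$ is onto. It is an isomorphism, because $H_1(X'\setminus S')=\mathbb Z$.

Surgery on $S'$ gives a closed smooth manifold $Y$ with $\pi_1Y=\mathbb Z$ and $b_2(Y)=b_2(X)+c$. The exterior of $S$ embeds in $Y$, inducing an isomorphism on $\pi_1$. Hence its form $M$ maps isometrically, and so injectively, into the nonsingular form of $Y$, which has the same rank.

By Lemma 9(3), the form of $Y$ is $K$. It is extended by Lemma 8. Thus $M\cong M_0$, and $S$ is standard by (CM2). ∎
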